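\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{$\ell$-adic independence of points of low degree on $X_0^+(N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcounter{teo}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{thm}[teo]{Theorem}
\newtheorem{cor}[teo]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Flb}{\overline{\mathbb{F}}_\ell}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\dia}[1]{\langle #1\rangle}

\begin{document}
\maketitle

\begin{abstract}
Fix a prime $\ell$. We prove that on $X_0^+(N)$, $X_0(N)$ and $X_1(N)$, with
$\ell\nmid N$, non-cuspidal points of total degree at most $c\,g/\log g$ have
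$\Q_\ell$-linearly independent abelian logarithms, where $g$ is the genus and
$c>0$ depends only on $\ell$. For odd $\ell$ and points with distinct,
non-special reductions, the range becomes linear in $g$, and linear forms in
these logarithms satisfy a lower bound which involves neither the heights of the
points nor the archimedean size of the coefficients. We give applications to
Chabauty's method in higher degree and to the non-divisibility of Heegner points.
\end{abstract}

\section{Introduction}

Let $C$ be a smooth projective curve of genus $g_C\geq 2$ over a number field
$K$. Faltings proved that $C(K)$ is finite, but the set $\Gamma_d'(C,K)$ of
points of degree $d$ over $K$ can be infinite when $d>1$. For $d=3$ and $K=\Q$,
the levels for which this happens were found by Jeon \cite{Jeo21} for $X_0(N)$
and by Bars and Dalal \cite{BD22} for $X_0^+(N)=X_0(N)/w_N$. By the results of
Frey \cite{Fr94} and Abramovich \cite{Ab96}, the set $\Gamma_d'(X_0^+(N),\Q)$ is
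finite for every $d$ below a constant multiple of
$\psi(N)=N\prod_{q\mid N}(1+1/q)$.

A standard tool for the study of these finite sets is Chabauty's method on
symmetric powers \cite{Si09}. One takes a subgroup $\Gamma$ of the
Mordell--Weil group of the Jacobian $J$ and looks for the effective divisors of
degree $d$ over $\Q_\ell$ whose class lies in the closure of $\Gamma$ in
$J(\Q_\ell)$. Two questions arise: what is the dimension of this closure, and
does it contain $\ell$-adic solutions other than the global ones? Both concern
linear relations with coefficients in $\Q_\ell$ between logarithms of points.

As with Leopoldt's conjecture, independence over $\Z$ is not known to exclude
such relations. For a simple abelian variety of dimension $g$ over $\Q$ and a
group of rational points of rank $r$, Poonen conjectured that the closure has
dimension $\min(r,g)$, and Waldschmidt \cite{Wa11} proved the lower bound
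$rg/(r+2g)$ by transcendence methods. For a single point the question is only
whether it is torsion, and on $X_0(p)$ this was settled by Baker \cite{Ba00} and
Tamagawa \cite{Ta01}.

In this paper we answer both questions for the groups generated by points of
low total degree on modular curves.

For a point $P$ of a modular curve over $\Qlb$ we write $\log P$ for the
logarithm of the class $[P-c]$, where $c$ is a cusp. By the Manin--Drinfeld
theorem it does not depend on $c$. The Lie algebra of the Jacobian carries the
norm $\|\cdot\|$ whose unit ball is given by the N\'eron model, with
$|\ell|=1/\ell$. We call a point of $X_0(N)$ over $\Flb$ \emph{regular} if it is
not a cusp and the pair that it represents has no automorphism other than
$\pm1$. This holds whenever $j\neq 0,1728,\infty$.

Our main result is the following.

\begin{thm}\label{main}
Let $N\geq2$, let $\ell\nmid N$ be a prime and let $J$ be the Jacobian of
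$X_0^+(N)$. Let $S$ be a set of $k$ non-cuspidal points of $X_0^+(N)(\Qlb)$
which is stable under the inertia group.
\begin{enumerate}
\item If
$$k<\frac{\psi(N)}{300\,\ell^2\log_2\psi(N)},$$
then the vectors $\log P$, $P\in S$, are linearly independent over $\Q_\ell$.
\item Suppose that $\ell$ is odd, that the points of $X_0(N)$ above $S$ have
distinct regular reductions, and that $k<\psi(N)/(2c_\ell)$, where
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
$\ell$&$3$&$5$&$7$&in general\\
\hline
$c_\ell$&$240$&$468$&$800$&$12(\ell+1)(\ell^2+1)/(\ell-1)$\\
\hline
\end{tabular}
\end{center}
Then the field $L$ generated over $\Q_\ell$ by the points of $S$ is unramified,
the vectors $\log P$, $P\in S$, form part of a $\Z_\ell$-basis of $\log J(L)$,
and
$$\Big\|\sum_{P\in S}m_P\log P\Big\|\geq\frac1\ell\,\max_{P\in S}|m_P|
\qquad\text{for all }m_P\in\Q_\ell.$$
\end{enumerate}
\end{thm}

The same holds for $X_0(N)$, $X_1(N)$ and the curves between them (Theorems
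\ref{indep} and \ref{unit}). One can take for $S$ all the conjugates of some
algebraic points, or any set of points over a number field unramified at
$\ell$. The points need not be algebraic over $\Q$. For fixed $\ell$ the range
in (i) is optimal up to a constant and the logarithm: the genus $g$ is at most
$\psi(N)/12+1$, and the logarithms of any $g+1$ points over $\Q_\ell$ are
dependent.

\begin{cor}\label{chab}
Keep $N$, $\ell$ and $J$ as above, and let $B$ be the upper bound for $k$ in
Theorem \ref{main}(i). For a subgroup $\Gamma\subset J(\Q)$, let $r$ be the
dimension of its closure in $J(\Q_\ell)$. Let $\mathcal{C}_d(\Gamma)$ be the set
of effective divisors $D$ of degree $d$ on $X_0^+(N)$, defined over $\Q_\ell$,
such that a non-zero multiple of $[D-d\infty]$ lies in this closure.
\begin{enumerate}
\item If $(r+1)d<B$, then $\mathcal{C}_d(\Gamma)$ is finite, and its elements
involve altogether at most $rd$ non-cuspidal geometric points.
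\item Suppose that $\Gamma$ is generated by the classes
$[x_i-\deg(x_i)\infty]$ of distinct non-cuspidal closed points $x_1,\dots,x_s$
over $\Q$, and that $d+\sum\deg x_i<B$. Then $r=s$, and every element of
$\mathcal{C}_d(\Gamma)$ is a sum of cusps and of points among the $x_i$.
\end{enumerate}
\end{cor}

For instance, if $3s+3<B$, the closure of the group generated by $s$ cubic
points contains no further cubic point, whether over $\Q$ or over $\Q_\ell$,
apart from cusps. Our second application goes in the direction opposite to the
theorems of Cornut \cite{Cor02} and Vatsal \cite{Va03}, in which the newform is
fixed and the conductor of the order grows.

\begin{cor}\label{heeg}
Let $\mathcal{O}$ be an imaginary quadratic order of discriminant $D<-4$, with
class number $h$ and ring class field $H$. Let $\mathfrak{n}$ be an invertible
ideal with $\mathcal{O}/\mathfrak{n}\cong\Z/N\Z$, and let $\ell\nmid 2ND$ be a
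prime which splits in $\mathcal{O}$. If $h<\psi(N)/c_\ell$, then the $h$ Heegner
classes
$$y_{\mathfrak a}=[(\C/\mathfrak{a},\,\mathfrak{n}^{-1}\mathfrak{a}/\mathfrak{a})-\infty],
\qquad \mathfrak{a}\in\operatorname{Pic}(\mathcal{O}),$$
are linearly independent in
$(J_0(N)(H)/\mathrm{torsion})\otimes\Flb$. In particular
$\sum\chi(\mathfrak a)y_{\mathfrak a}\neq0$ there, for every character
$\chi:\operatorname{Pic}(\mathcal{O})\to\Flb^\times$.
\end{cor}

These results do not determine $\Gamma_3'(X_0^+(N),\Q)$. For prime $N$ the rank
of $J(\Q)$ is expected to be at least the genus, which puts $\Gamma=J(\Q)$
outside the range of Corollary \ref{chab}.

The ingredients of the proof have their origin in earlier work. In
\cite{DKSS,DS} the Eichler--Shimura operator is used to kill rational torsion,
and a gonality bound then turns a linear equivalence into an equality of
divisors. That argument needs small integer multiplicities. Abelian integrals on
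residue discs were used to study torsion points by Coleman \cite{Co85,Co87}, and
arithmetic jets by Buium \cite{Bu96}. The computation in \S\ref{ord} is close to
the Serre--Tate expansions of Buium and Poonen \cite{BP09}, who treat special
points on a fixed elliptic quotient. Here we use the Eichler--Shimura operator
to obtain a divisor of degree zero on \emph{each} residue disc, and we use the
gonality modulo $\ell$ to prescribe a differential on all these discs at once.
Only the number of points enters, so the multiplicities can be arbitrary
$\ell$-adic numbers. No machine computation is used.

\section{General considerations}

Let $N\geq2$ and let $\Delta$ be a subgroup of $(\Z/N\Z)^\times$ containing
$-1$. Until \S\ref{plus} we work with $X=X_\Delta(N)=X_1(N)/\Delta$. Its
non-cuspidal points are the pairs $(E,Q)$, with $Q$ a point of order $N$ taken
modulo $\Delta$. We write $J$ for its Jacobian, $g$ for its genus and $\mu$ for
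the degree of the $j$-map. Thus $\mu=\psi(N)$ for $X=X_0(N)$.

Fix a prime $\ell\nmid N$. Let $R\subset\C_\ell$ be the ring of Witt vectors of
$\Flb$, and let $v$ be the valuation with $v(\ell)=1$. The curve $X$ has a
smooth proper model $\mathcal{X}$ over $\Z_\ell$ \cite{KM85}. We denote by
$\overline{X}$ its fibre over $\Flb$, by $F$ the Frobenius morphism of
$\overline{X}$, and by a bar the reduction of points and divisors. Regular
points of $\overline{X}$ are defined as for $X_0(N)$. The completed local ring
of $\mathcal{X}_R$ at $y\in\overline{X}(\Flb)$ is a power series ring $R[[t]]$.
We call such a $t$ a parameter on the residue disc of $y$.

Divisors have their points in $X(\Qlb)$ and their coefficients in $\Q_\ell$. We
extend $\log$ linearly to them. For $\omega\in H^0(\mathcal{X}_R,\Omega^1)$ we
write $\int_Z\omega$ for the value of $\omega$ on $\log Z$, so that
$\|\log Z\|=\max_\omega|\int_Z\omega|$. If $Z$ has degree zero on every residue
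disc, then $\int_Z\omega$ is obtained by integrating the expansion of $\omega$
term by term on each disc \cite{Co85}.

Consider the operators
$$T(E,Q)=\sum_{\#C=\ell}(E/C,Q+C),\qquad \dia{a}(E,Q)=(E,aQ).$$
Choose a lift $\sigma\in\operatorname{Gal}(\Qlb/\Q_\ell)$ of Frobenius and put
$$\Psi=\sigma^2-T\sigma+\ell\dia{\ell}.$$
The operators $\sigma$, $T$ and $\dia{a}$ commute and preserve cuspidal
divisors. They also act $\Q_\ell$-linearly on $\Lie J\otimes\Qlb$, without
increasing the norm. Therefore
\begin{equation}\label{equiv}
\log\Psi Z=\Psi\log Z,\qquad \|\log\Psi Z\|\leq\|\log Z\|.
\end{equation}
The Eichler--Shimura congruence says that, for every $P\in X(\Qlb)$,
\begin{equation}\label{ES}
\overline{T\sigma P}=F^2\overline{P}+\ell\,\dia{\ell}\overline{P}.
\end{equation}
Hence $\Psi Z$ has degree zero on every residue disc, for any divisor $Z$.

The next lemma is a form of Ogg's argument \cite{Ogg74}; see also \cite{Po07}.

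\begin{lema}\label{gon}
Every non-constant function on $\overline{X}$ has degree at least
$$\gamma:=\frac{(\ell-1)\mu}{12(\ell^2+1)}.$$
\end{lema}
\begin{proof}
By the mass formula, $\overline{X}$ has at least $(\ell-1)\mu/12$ supersingular
points. On a supersingular curve, multiplication by $\ell$ is purely inseparable
of degree $\ell^2$. Hence $F^2y=\dia{\ell}y$ at each of these points. If
$f:\overline{X}\to\mathbb{P}^1$ has degree $n\geq1$, the maps $f\circ F^2$ and
$f\circ\dia{\ell}$ have degrees $\ell^2n$ and $n$. They are thus distinct, and
they agree at no more than $(\ell^2+1)n$ points. Since they agree at all
supersingular points, $n\geq\gamma$.
\end{proof}

\begin{lema}\label{interp}
Let $A=\sum e_y\,y$ be an effective divisor on $\overline{X}$ with
$\deg A<\gamma$, and choose a parameter at each point of its support. Then the
map
$$H^0(\mathcal{X}_R,\Omega^1)\longrightarrow\bigoplus_y\big(R[[t]]/t^{e_y}\big)\,dt$$
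is surjective.
\end{lema}
\begin{proof}
By Nakayama's lemma we may work modulo $\ell$, where the source becomes
$H^0(\overline{X},\Omega^1)$. Lemma \ref{gon} gives $h^0(A)=1$. By Riemann--Roch
the kernel then has dimension $g-\deg A$, and the target has dimension $\deg A$.
\end{proof}

The proof of the following lemma follows that of \cite[Proposition 2.2]{DS}.

\begin{lema}\label{inj}
If $Z\neq0$ has no cusp in its support, then $\Psi Z\neq0$.
\end{lema}
\begin{proof}
We attach an integer $\nu(E)\geq0$ to each elliptic curve over $\Qlb$. If $E$
has complex multiplication, $\nu(E)$ is the $\ell$-adic valuation of the
conductor of $\operatorname{End}(E)$. Otherwise we fix one curve $E_0$ in the
class of $E$ under isogenies of $\ell$-power degree, and let $\ell^{\nu(E)}$ be
the degree of the cyclic isogeny $E_0\to E$. In both cases the structure of the
$\ell$-isogeny graph (a volcano or a tree) gives two facts:
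\begin{itemize}
\item every $E$ has a subgroup $C$ of order $\ell$ with $\nu(E/C)=\nu(E)+1$;
\item if $\nu(E')\geq1$, exactly one subgroup $C'\subset E'$ of order $\ell$
satisfies $\nu(E'/C')<\nu(E')$.
\end{itemize}

Suppose that $\Psi Z=0$, that is, $TZ=\sigma Z+\ell\dia{\ell}\sigma^{-1}Z$. The
space $V$ spanned by the divisors $\dia{a}\sigma^iZ$, $i\in\Z$, is then stable
under $T$. The union $U$ of the supports of its elements is finite. Take
$x=(E,Q)\in U$ with $\nu(E)$ maximal, and $Z_1\in V$ with $x$ in its support.
Put $x'=(E/C,Q+C)$, with $C$ as in the first fact.

If $x'$ occurs in $Tx''$ for some $x''=(E'',Q'')\in U$, then the dual isogeny
$E/C\to E''$ lowers $\nu$. By the second fact its kernel is $E[\ell]/C$. It
follows that $\dia{\ell}x''=\dia{\ell}x$, so $x''=x$. Therefore $x'$ has a
non-zero coefficient in $TZ_1$. This gives $x'\in U$, contrary to the choice of
$x$.
\end{proof}

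\section{The curve $X_\Delta(N)$, with points of arbitrary reduction}

We first treat divisors of degree zero on each residue disc.

\begin{prop}\label{tiny}
Let $S'\subset X(\Qlb)$ be a set of at most $k'$ points, stable under inertia.
Let $M\geq1$ be an integer such that
$$Mk'<\gamma\qquad\text{and}\qquad \ell^j\geq(j+1)k'\ \text{ for all }j\geq M.$$
If $Z'\neq0$ is supported on $S'$ and has degree zero on every residue disc,
then $\log Z'\neq0$.
\end{prop}
\begin{proof}
Write $Z'=\sum z_PP$. For each $y$ in the reduction of $S'$, let $S'_y$ be the
set of points of $S'$ which reduce to $y$, put $k_y=\#S'_y$, and choose a
parameter $t$. Inertia permutes $S'_y$, so
$$\phi_y(t)=\prod_{P\in S'_y}\big(t-t(P)\big)$$
lies in $R[t]$, and $\phi_y\equiv t^{k_y}\pmod\ell$. The ring
$A_y=R[t]/(\phi_y)$ has the $R$-basis $1,t,\dots,t^{k_y-1}$, and
$t^{k_y}\in\ell A_y$. Consider the $R$-linear map
$$\lambda_y:A_y\longrightarrow\C_\ell,\qquad
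\lambda_y(G)=\sum_{P\in S'_y}z_P\,G(t(P)).$$
We have $\lambda_y(1)=0$ by hypothesis. The values $t(P)$, $P\in S'_y$, are
distinct, so by Vandermonde's determinant the maps $\lambda_y$ are not all zero.
Let $a$ be the minimum of $v(\lambda_y(t^n))$ over all $y$ and all $n<k_y$. It is
finite, and it is attained at a pair $(y_0,n_0)$ with $1\leq n_0<k_{y_0}$. Since
$v(\lambda_y(G))\geq a$ for every $G\in A_y$, we obtain
\begin{equation}\label{decay}
v(\lambda_y(t^n))\geq a+\lfloor n/k_y\rfloor\qquad(n\geq0).
\end{equation}

As $\sum_yMk_y<\gamma$, Lemma \ref{interp} provides
$\omega\in H^0(\mathcal{X}_R,\Omega^1)$ which is congruent to $d(t^{n_0})$
modulo $t^{Mk_{y_0}}$ at $y_0$, and to $0$ modulo $t^{Mk_y}$ at every other $y$.
Integrating term by term,
$$\int_{Z'}\omega=\lambda_{y_0}(t^{n_0})+\sum_y\ \sum_{n>Mk_y}
c_{y,n}\,\frac{\lambda_y(t^n)}{n},\qquad c_{y,n}\in R.$$
In a term of the double sum put $j=\lfloor n/k_y\rfloor\geq M$. Then
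$n<(j+1)k'\leq\ell^j$, so $v(n)\leq j-1$. By \eqref{decay} this term has
valuation at least $a+1$. Thus $\int_{Z'}\omega$ has valuation $a$, and it is
not zero.
\end{proof}

\begin{thm}\label{indep}
Let $S$ be a set of $k$ non-cuspidal points of $X_\Delta(N)(\Qlb)$, stable under
inertia. If $k<\mu/(150\,\ell^2\log_2\mu)$, then the vectors $\log P$, $P\in S$,
are linearly independent over $\Q_\ell$.
\end{thm}
\begin{proof}
Let $Z\neq0$ be supported on $S$ and put $Z'=\Psi Z$. By Lemma \ref{inj} we have
$Z'\neq0$, and by \eqref{ES} it has degree zero on every residue disc. It is
supported on
$$S'=\sigma^2S\ \cup\ \dia{\ell}S\ \cup\ \bigcup_{P\in S}\operatorname{supp}(T\sigma P).$$
This set has at most $k'=(\ell+3)k$ points. It is stable under inertia, because
the inertia group is normal in $\operatorname{Gal}(\Qlb/\Q_\ell)$.

We check the conditions of Proposition \ref{tiny} with
$M=\lfloor2\log_2\mu\rfloor$. From $\ell+3\leq5(\ell-1)$ and
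$\ell^2+1\leq5\ell^2/4$ we get
$$Mk'<\frac{(\ell+3)\mu}{75\,\ell^2}\leq\gamma .$$
Since $k\geq1$, the hypothesis forces $\mu>600$, so $M\geq6$. It also gives
$k'\leq\mu/2$. For $j\geq M$ we then have $2^{j/2}\geq j+1$ and
$2^{j/2}\geq\mu/2\geq k'$, whence $\ell^j\geq(j+1)k'$.

Proposition \ref{tiny} gives $\log Z'\neq0$, and \eqref{equiv} gives
$\log Z\neq0$.
\end{proof}

\section{The curve $X_\Delta(N)$, with points of regular reduction}

In this section $\ell$ is odd. We compute $\int_{\Psi Z}\omega$ modulo $\ell^2$
when the points of $Z$ are unramified.

Let $D=P_1+\dots+P_n$ be a divisor contained in one residue disc and stable
under inertia. Its polynomial has the form
$$\prod_{i=1}^n\big(t-t(P_i)\big)=t^n+b_1(D)t^{n-1}+\dots+b_n(D),
\qquad b_i(D)\in\ell R.$$
We put $b_i(D)=0$ for $i>n$.

\begin{lema}\label{lin}
Let $\omega=\sum_{i\geq1}c_it^{i-1}dt$ with $c_i\in R$, and let
$G=\sum_{i\geq1}c_it^i/i$. Then
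$$\sum_{i=1}^nG(t(P_i))\equiv-\sum_{i=1}^nc_i\,b_i(D)\pmod{\ell^2R}.$$
\end{lema}
\begin{proof}
Let $p_i$ be the $i$-th power sum of $t(P_1),\dots,t(P_n)$. The left side is
$\sum_{i\geq1}c_ip_i/i$. As formal power series in $x$,
$$\sum_{i\geq1}\frac{p_i}{i}x^i=-\log\big(1+b_1(D)x+\dots+b_n(D)x^n\big).$$
Since $\ell$ is odd, $\ell^j/j\in\ell^2\Z_\ell$ for all $j\geq2$. Hence
$p_i/i\equiv-b_i(D)\pmod{\ell^2R}$ for every $i$.
\end{proof}

Fix a regular point $y$ and put $y'=\dia{\ell}y$. The points $Fy$ and $y'$ are
also regular. As $-1$ acts trivially on deformations, the completed local rings
of $\mathcal{X}_R$ at these points are the universal deformation rings of the
underlying elliptic curves. Let $P$ be a point reducing to $y$ and defined over
an unramified extension of $\Q_\ell$. We describe $T\sigma P$ on the disc of
$y'$.

\subsection{Ordinary reduction}\label{ord}

Write $T\sigma P=P^{\mathrm{can}}+D_P$, where $P^{\mathrm{can}}$ is the quotient
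of $\sigma P$ by its canonical subgroup. Both parts are stable under inertia.
The divisor $D_P$ has degree $\ell$ and lies in the disc of $y'$.

The dual of a non-canonical $\ell$-isogeny is canonical. Hence, for suitable
Serre--Tate coordinates $q$ at $Fy$ and $q'$ at $y'$, the corresponding branch of
the Hecke correspondence has the equation $q=q'^{\,\ell}$ (see \cite{Ka81}). With
the parameter $t=q'-1$, the polynomial of $D_P$ is $(1+t)^\ell-q(\sigma P)$. Its
coefficient of $t$ gives
\begin{equation}\label{bord}
b_{\ell-1}(D_P)=\ell .
\end{equation}

\subsection{Supersingular reduction}

Here $F^2y=y'$, so $D_P:=T\sigma P$ has degree $\ell+1$ and lies in the disc of
$y'$. By \cite[Theorems 6.6.1 and 13.4.7]{KM85}, the completed local ring of the
Hecke correspondence at the point above $Fy$ is a regular ring. For suitable
parameters $u$ at $Fy$ and $t$ at $y'$, it has the form $R[[u,t]]/(\Phi)$ with
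$$\Phi(u,t)\equiv(t-u^\ell)(t^\ell-u)\pmod\ell .$$
By Weierstrass preparation we can take $\Phi$ monic of degree $\ell+1$ in $t$.
Regularity means that $\Phi\notin(\ell,u,t)^2$, which forces $v(\Phi(0,0))=1$.

The polynomial of $D_P$ is $\Phi(u_0,t)$, where $u_0=u(\sigma P)\in\ell R$. Since
$\Phi(u,0)\equiv u^{\ell+1}\pmod\ell$, its constant term satisfies
\begin{equation}\label{bss}
b_{\ell+1}(D_P)\equiv\Phi(0,0)\pmod{\ell^2}.
\end{equation}

\subsection{The lower bound}

In both \eqref{bord} and \eqref{bss} the right side has valuation $1$ and does
not depend on $P$. This gives the following result.

\begin{prop}\label{val1}
Let $L/\Q_\ell$ be finite and unramified, and let $Z=\sum_{i=1}^km_iP_i$ with
$P_i\in X(L)$, $m_i\in\Z_\ell$ and $k<\mu/c_\ell$. Suppose that
$m=\sum_{\overline{P}_i=y}m_i$ is a unit for some regular point $y$. Then there
is $\omega\in H^0(\mathcal{X}_R,\Omega^1)$ with
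$v\big(\int_{\Psi Z}\omega\big)=1$.
\end{prop}
\begin{proof}
Put $n=\ell-1$ if $y$ is ordinary and $n=\ell+1$ if $y$ is supersingular, so
that $n\geq2$. The divisor
$$A=\sum_{i=1}^k\big(F^2\overline{P}_i+\ell\,\dia{\ell}\overline{P}_i\big)=\sum_ze_z\,z$$
has degree $(\ell+1)k<\gamma$, and $e_{y'}\geq n$. At $y'$ we use the parameter
chosen above. By Lemma \ref{interp} there is $\omega$ which is congruent to
$t^{n-1}dt$ modulo $t^{e_{y'}}$ at $y'$, and to $0$ modulo $t^{e_z}$ at every
other point $z$ of $A$.

Each of the divisors $\sigma^2P_i$, $\dia{\ell}P_i$ and $T\sigma P_i$ is stable
under inertia, and its part in the disc of $z$ has degree at most $e_z$. We
apply Lemma \ref{lin} to all these parts, treating $P_i^{\mathrm{can}}$ and
$D_{P_i}$ separately when $\overline{P}_i=y$ is ordinary. Modulo $\ell^2$, a part
$D$ contributes $-b_n(D)$ if it lies in the disc of $y'$, and $0$ otherwise.

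As $n\geq2$, the parts of degree one contribute $0$. By \eqref{ES}, the only
other parts in the disc of $y'$ are the $D_{P_i}$ with $\overline{P}_i=y$, and
they occur in $\Psi Z$ with coefficient $-m_i$. Thus
$$\int_{\Psi Z}\omega\equiv\sum_{\overline{P}_i=y}m_i\,b_n(D_{P_i})\pmod{\ell^2}.$$
By \eqref{bord} or \eqref{bss}, the right side is congruent to $m\ell$ or to
$m\Phi(0,0)$. In both cases it has valuation $1$.
\end{proof}

\begin{thm}\label{unit}
Let $\ell$ be odd and let $L/\Q_\ell$ be finite and unramified. Let
$P_1,\dots,P_k\in X_\Delta(N)(L)$ have distinct regular reductions, with
$k<\mu/c_\ell$. Then $\log P_1,\dots,\log P_k$ form part of a $\Z_\ell$-basis of
$\log J(L)$, and
$$\Big\|\sum m_i\log P_i\Big\|\geq\frac1\ell\max|m_i|
\qquad\text{for all }m_i\in\Q_\ell.$$
\end{thm}
\begin{proof}
Let $Z=\sum m_iP_i$ with $\max|m_i|=1$. Proposition \ref{val1} gives
$\|\log\Psi Z\|\geq1/\ell$. The inequality follows from \eqref{equiv} and
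scaling.

The group $\log J(L)$ is a free $\Z_\ell$-module of finite rank, so it remains
to show that $\log Z\notin\ell\log J(L)$. Suppose that $\log Z=\ell\log\alpha$
with $\alpha\in J(L)$. By \eqref{ES}, the point $\Psi\alpha\in J(L)$ reduces to
zero. Since $L$ is unramified, $\|\log\Psi\alpha\|\leq1/\ell$. Then
$\|\log\Psi Z\|\leq1/\ell^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{heeg}]
The statement is empty unless $N\geq2$. Let $L$ be a completion of $H$ above
$\ell$. It is unramified because $\ell\nmid D$. By Deuring's theory, the $h$
curves $\C/\mathfrak a$ have pairwise non-isomorphic ordinary reductions, all
with endomorphism ring $\mathcal{O}$. As $\mathcal{O}^\times=\{\pm1\}$, the
Heegner points have distinct regular reductions on $X_0(N)$. By Theorem
\ref{unit}, their logarithms are independent over $\F_\ell$ in
$\log J(L)/\ell\log J(L)$. Hence the $y_{\mathfrak a}$ are independent in
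$(J_0(N)(H)/\mathrm{torsion})\otimes\F_\ell$, and they remain so over $\Flb$.
\end{proof}

\section{The curve $X_0^+(N)$}\label{plus}

Now $J$ denotes the Jacobian of $X_0^+(N)$. Let $\pi:X_0(N)\to X_0^+(N)$ be the
quotient map. Pull-back by $\pi$ preserves cuspidal divisors, so
$\log\pi^*Z=\pi^*\log Z$. The homomorphism $\pi^*:J\to J_0(N)$ extends to the
N\'eron models, so it does not increase the norm on Lie algebras.

\begin{proof}[Proof of Theorem \ref{main}]
The set $\pi^{-1}(S)$ is stable under inertia and consists of at most $2k$
non-cuspidal points.

(i) If $Z\neq0$ is supported on $S$, then $\pi^*Z\neq0$. Theorem \ref{indep},
with $\mu=\psi(N)$, gives $\log\pi^*Z\neq0$. Hence $\log Z\neq0$.

(ii) Inertia permutes $\pi^{-1}(S)$ without changing reductions, and these are
distinct. So it fixes each of these points, which are therefore defined over a
finite unramified extension $L'$. We have $L\subset L'$.

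Let $Z=\sum m_PP$ with $\max|m_P|=1$. As $\ell$ is odd, the coefficients of
$\pi^*Z$ also have maximal absolute value $1$. By Theorem \ref{unit} we have
$\|\log\pi^*Z\|\geq1/\ell$ and $\log\pi^*Z\notin\ell\log J_0(N)(L')$. Hence
$\|\log Z\|\geq1/\ell$ and $\log Z\notin\ell\log J(L)$, which gives both
assertions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{chab}]
Let $V$ be the $\Q_\ell$-span of $\log\Gamma$. It has dimension $r$, and it
contains $\log D$ for every $D\in\mathcal{C}_d(\Gamma)$. Write $D^\circ$ for the
non-cuspidal part of $D$. It is defined over $\Q_\ell$, and
$\log D^\circ=\log D$.

(i) Any $r+1$ of the divisors $D^\circ$ are supported on a Galois-stable set of
at most $(r+1)d<B$ points, and their logarithms are linearly dependent. By
Theorem \ref{main}(i), the divisors themselves are linearly dependent. So all
the $D^\circ$ lie in the span of at most $r$ of them, and they involve at most
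$rd$ points. As there are finitely many cusps, $\mathcal{C}_d(\Gamma)$ is finite.

(ii) Regard each $x_i$ as the sum of its geometric points. These divisors have
disjoint supports, so Theorem \ref{main}(i) shows that the $\log x_i$ are
independent. Thus $r=s$.

For $D\in\mathcal{C}_d(\Gamma)$, write $\log D=\sum m_i\log x_i$ with
$m_i\in\Q_\ell$. The divisor $D^\circ-\sum m_ix_i$ has logarithm zero, and it is
supported on a Galois-stable set of fewer than $B$ non-cuspidal points. Hence it
is zero. Since $D$ is effective, the $m_i$ are non-negative integers.
\end{proof}

\begin{thebibliography}{DKSS}

\bibitem[Ab96]{Ab96} D. Abramovich, \emph{A linear lower bound on the gonality
of modular curves}, Internat. Math. Res. Notices 1996, no. 20, 1005--1011.

\bibitem[Ba00]{Ba00} M. Baker, \emph{Torsion points on modular curves},
Invent. Math. 140 (2000), 487--509.

\bibitem[BD22]{BD22} F. Bars and T. Dalal, \emph{Infinitely many cubic points
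for $X_0^+(N)$ over $\Q$}, arXiv:2207.03727.

\bibitem[Bu96]{Bu96} A. Buium, \emph{Geometry of $p$-jets}, Duke Math. J. 82
(1996), 349--367.

\bibitem[BP09]{BP09} A. Buium and B. Poonen, \emph{Independence of points on
elliptic curves arising from special points on modular and Shimura curves, II:
local results}, Compos. Math. 145 (2009), 566--602.

\bibitem[Co85]{Co85} R. Coleman, \emph{Torsion points on curves and $p$-adic
abelian integrals}, Ann. of Math. 121 (1985), 111--168.

\bibitem[Co87]{Co87} R. Coleman, \emph{Ramified torsion points on curves},
Duke Math. J. 54 (1987), 615--640.

\bibitem[Cor02]{Cor02} C. Cornut, \emph{Mazur's conjecture on higher Heegner
points}, Invent. Math. 148 (2002), 495--523.

\bibitem[DKSS]{DKSS} M. Derickx, S. Kamienny, W. Stein and M. Stoll,
\emph{Torsion points on elliptic curves over number fields of small degree},
Algebra Number Theory 17 (2023), 267--308.

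\bibitem[DS]{DS} M. Derickx and M. Stoll, \emph{Prime order torsion on elliptic
curves over number fields. Part I: Asymptotics}, arXiv:2505.14109.

\bibitem[Fr94]{Fr94} G. Frey, \emph{Curves with infinitely many points of fixed
degree}, Israel J. Math. 85 (1994), 79--83.

\bibitem[Jeo21]{Jeo21} D. Jeon, \emph{Modular curves with infinitely many cubic
points}, J. Number Theory 219 (2021), 344--355.

\bibitem[Ka81]{Ka81} N. Katz, \emph{Serre--Tate local moduli}, in: Surfaces
alg\'ebriques, Lecture Notes in Math. 868, Springer, 1981, 138--202.

\bibitem[KM85]{KM85} N. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic
curves}, Ann. of Math. Studies 108, Princeton University Press, 1985.

\bibitem[Ogg74]{Ogg74} A. Ogg, \emph{Hyperelliptic modular curves},
Bull. Soc. Math. France 102 (1974), 449--462.

\bibitem[Po07]{Po07} B. Poonen, \emph{Gonality of modular curves in
characteristic $p$}, Math. Res. Lett. 14 (2007), 691--701.

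\bibitem[Si09]{Si09} S. Siksek, \emph{Chabauty for symmetric powers of curves},
Algebra Number Theory 3 (2009), 209--236.

\bibitem[Ta01]{Ta01} A. Tamagawa, \emph{Ramification of torsion points on curves
with ordinary semistable Jacobian varieties}, Duke Math. J. 106 (2001),
281--319.

\bibitem[Va03]{Va03} V. Vatsal, \emph{Special values of anticyclotomic
$L$-functions}, Duke Math. J. 116 (2003), 219--261.

\bibitem[Wa11]{Wa11} M. Waldschmidt, \emph{On the $p$-adic closure of a subgroup
of rational points on an Abelian variety}, Afr. Mat. 22 (2011), 79--89.

\end{thebibliography}
\end{document}
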